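# Information Inequalities and Exact Performance Limits for Distributed Testing and Estimation of a Binary Correlation

Claude

*Autonomous unpublished manuscript*

**Abstract.** A decision center often holds one of two correlated sequences and receives only a compressed description of the other. Finding the best error exponent for testing the correlation, and the best accuracy for estimating it, are problems that date from the 1980s. Both have remained open even for uniform bits related by a binary symmetric channel.

The difficulty is in the converse. The usual arguments are tight when one hypothesis makes the sequences independent, but they lose when two dependent laws are compared.

We solve both problems for the doubly symmetric binary source. We find the Stein exponent at every rate for every pair of non-negative correlations, and show that the quantize-and-bin scheme of Shimokawa, Han and Amari is optimal. We also find the largest Fisher information and the local minimax mean square error at every rate and every correlation. The method follows an idea of Fahs and Abou-Faycal: Fisher information is defined as the derivative of entropy along the non-Gaussian noise at hand, and an inequality for it is then integrated. Here the noise consists of Poisson bit flips.

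## I. Introduction

Inference from data that are compressed before they are brought together is a basic task in sensor networks and distributed learning. Berger [2] proposed it as a subject for information theory. Ahlswede and Csiszár [3] formulated the testing problem, Zhang and Berger [4] the estimation problem, and Han and Amari [5] surveyed both. Multi-letter characterizations are available [3], [6], but computable ones are known only in special cases.

We consider the standard binary example. The vector $X$ is uniform on $\{-1,1\}^n$, and $Y_i=X_iN_i$, where the $N_i\in\{-1,1\}$ are IID, independent of $X$, and have mean $\rho\in(-1,1)$. The crossover probability is $q=(1-\rho)/2$. An *encoder of rate $R$* is a map $M=f(X)$ with at most $e^{nR}$ values, and the center observes $(M,Y)$.

Logarithms are natural, and $h$ and $d$ denote the binary entropy and divergence. When $X$ itself is available, the answers are classical:

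- For testing the null hypothesis $\rho=\rho_0$ against $\rho=\rho_1$ with small type I error, the best type II error exponent is $d(q_0\|q_1)$.
- For estimating $\rho$, the Fisher information is $n/(1-\rho^2)$, and the empirical correlation attains the Cramér–Rao bound.

Under a rate constraint, three things are needed:

1. The best type II error exponent as a function of $R$.
2. The largest Fisher information, with a matching estimator.
3. An information measure that links these quantities to the rate and is sharp for binary noise.

On the first objective, the following is known.

- Ahlswede and Csiszár [3] solved testing against independence, which is the case $\rho_1=0$. Rahman and Wagner [7] solved testing against conditional independence and derived general upper bounds. Kochman and Wang [8] and Wen and Gohari [9] refined those bounds, and Hadar, Liu, Polyanskiy and Shayevitz [10] gave bounds for testing correlations.
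- Han [11] improved the lower bound of [3], and Shimokawa, Han and Amari [12] added binning. The binary case is studied in [13]. Watanabe [14] showed that the scheme of [12] is suboptimal for certain products of binary sources.

To our knowledge, for $\rho_1>0$ the exponent was known only at rates high enough to attain $d(q_0\|q_1)$, and the smallest such rate was unknown.

On the second objective, achievable accuracies were given in [4], [6] and [15]. Amari [16] described the present binary "helper" case as a long-standing problem and studied linear-threshold encoders. For a fixed number of bits and unlimited samples, Hadar, Liu, Polyanskiy and Shayevitz [17] found the global minimax constant, even for interactive protocols. They determined the local risk up to a factor that depends on $\rho$.

For the third objective we borrow the main idea of Fahs and Abou-Faycal [1], who studied alpha-stable noise. They define Fisher information as the derivative of entropy along the noise semigroup, so that a de Bruijn identity holds by construction. They then prove a Fisher information inequality by data processing and integrate it to reach entropy bounds and a Cramér–Rao bound. They do not consider compression or hypothesis testing.

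This paper makes four contributions.

1. **An information measure for bit flips.** We apply the construction of [1] to the law of $Y$ given $M$. The equivocation $H(M|Y)$ is the integral of the resulting *jump Fisher information* (Theorem 1).
2. **Information inequalities.** We prove a sharp decay inequality for this measure (Theorem 2). From it we derive a sharp bound on the divergence between the two hypotheses in terms of $H(M|Y)$ (Theorem 3). This is the main new step, and it holds for every $n$ and every encoder.
3. **The optimal exponent.** Theorem 4 gives the exponent for all $R>0$ and all distinct $\rho_0,\rho_1\in[0,1)$. The achievability is that of [12], and the converse is new.
4. **A sharp Cramér–Rao bound.** Theorem 5 gives the optimal Fisher information and local minimax risk for all $R>0$ and all $\rho\in(-1,1)$.

Some of the tools have earlier relatives. The jump Fisher information is a GEXIT function in the sense of [18], and a nonlocal Fisher information in the sense of [19]. Our reductions to a single bit are in the spirit of Mrs. Gerber's lemma [20] and of the nonlinear log-Sobolev inequalities of [21]. Differentiating along a semigroup run at variable speed is a familiar device [22], and the speed we select comes from a one-bit Schrödinger bridge [23].

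Section II introduces the rate and exponent functions and the coding scheme. Section III defines the jump Fisher information, and Section IV proves the inequalities. Sections V and VI treat testing and estimation, and Section VII concludes. The one-dimensional calculations are in the appendices.

## II. The Rate and Exponent Functions

### A. Definitions and Properties

For $0\le x\le1$ let
$$\phi(x)=\ln2-h\Big(\frac{1-x}2\Big)=\sum_{k\ge1}\frac{x^{2k}}{2k(2k-1)},\qquad \phi'(x)=\operatorname{artanh}x .$$

**Definition 1 (Rate and Exponent Functions).** For $\gamma\in[0,1]$ and $\rho,\rho_0,\rho_1\in[0,1)$, set
$$W_\rho(\gamma)=\phi(\gamma)-\phi(\gamma\rho),\qquad \mathcal E(\gamma)=\sup_{\theta\in\mathbb R}\{\theta\gamma\rho_0-K_\gamma(\theta)\},\tag{1}$$
where
$$K_\gamma(\theta)=\frac{1+\gamma}2\ln(\cosh\theta+\rho_1\sinh\theta)+\frac{1-\gamma}2\ln(\cosh\theta-\rho_1\sinh\theta).$$

Suppose that $X$ is quantized to a vector $U$ with $\langle U,X\rangle=n\gamma$. Then $W_\rho(\gamma)$ is the rate needed to convey $U$ to a receiver that knows $Y$. Under $\rho_1$, the function $nK_\gamma$ is the log-moment generating function of $\langle U,Y\rangle$. Thus $\mathcal E(\gamma)$ is the exponent of the event that this statistic takes the value predicted by $\rho_0$.

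The following facts are proved in Appendix A.

**Property 1.**

- (i) $W_\rho(\gamma)$ is jointly continuous and increases strictly in $\gamma$ from $0$ to $h(q)$. Moreover $W_\rho(\gamma)\ge(1-\rho^2)\gamma^2/2$, and the ratio of the two sides tends to $1$ as $\gamma\to0$.
- (ii) The supremum in (1) is attained at the unique $\theta$ with $K_\gamma'(\theta)=\gamma\rho_0$. This $\theta$ has the sign of $\gamma(\rho_0-\rho_1)$. The function $\mathcal E$ is jointly continuous in $(\gamma,\rho_0,\rho_1)$.
- (iii) If $\rho_0\ne\rho_1$, then $\mathcal E$ increases strictly from $0$ to $d(q_0\|q_1)$.
- (iv) As $\gamma\to0$, or as $\rho_1\to\rho_0$,
$$\mathcal E(\gamma)=(1+o(1))\frac{\gamma^2(\rho_0-\rho_1)^2}{2(1-\rho_1^2)}.$$

### B. Application: Quantizing and Binning

We recall the scheme of [12] in the form that we need. Fix $R>0$, $\rho\in[0,1)$, $\gamma\in(0,1]$ and $\eta>0$. Choose $\gamma_n\to\gamma$ in $[0,1]$ with $n(1+\gamma_n)/2$ an integer.

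- **Code.** Draw $\lceil e^{n(\phi(\gamma)+\eta)}\rceil$ independent uniform codewords in $\{-1,1\}^n$. Give each one an independent uniform bin label among $\lfloor e^{nR}\rfloor$ values.
- **Encoder.** Select the first codeword $U$ with $\langle U,X\rangle=n\gamma_n$ and send its label. If there is none, the encoder *fails* and sends the first label.
- **Center.** Form the *list* of codewords $u$ in the received bin with $\langle u,Y\rangle\ge n(\gamma\rho-\eta)$. Codewords are distinguished by their indices.

Let $\mathcal A$ be the event that the encoder fails or that the list contains a codeword other than the selected one.

**Lemma 1 (Binning Error).** Averaged over the code, the encoder fails with probability at most $\exp(-e^{n\eta/2})$ for large $n$. Uniformly in the true correlation,
$$\mathbb P(\mathcal A)\le e^{-n(\Delta-o(1))},\qquad \Delta=R-\phi(\gamma)-\eta+\phi\big((\gamma\rho-\eta)^+\big).$$
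As $\eta\to0$, $\Delta\to R-W_\rho(\gamma)$.

*Proof.* A codeword matches $X$ with probability at least $e^{-n\phi(\gamma_n)}/(n+1)$, which gives the first claim. Each codeword is uniform and independent of $Y$. By Chernoff's bound it passes the threshold with probability at most $e^{-n\phi((\gamma\rho-\eta)^+)}$. Given $X$, $Y$ and all the codewords, an unselected codeword has the label of the selected one with probability $1/\lfloor e^{nR}\rfloor$. A union bound completes the proof. ∎

## III. Jump Fisher Information: An Information Measure for Bit Flips

Fix $n$ and an encoder. Let $Y_t$ be obtained from $Y_0=X$ by flipping the coordinates at the jump times of independent Poisson processes of rate $1/2$. This is a Lévy process on the group $\{-1,1\}^n$, and $(X,Y_t)$ is our source with correlation $e^{-t}$.

Let $p_t(m,y)$ be the law of $(M,Y_t)$, where $m$ ranges over the values taken by the encoder. It is positive for $t>0$ and satisfies
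$$\partial_tp_t=Lp_t,\qquad L=\sum_{i=1}^nL_i,\qquad L_iG(m,y)=\tfrac12\big(G(m,y^{i})-G(m,y)\big).$$
Here $y^i$ is $y$ with coordinate $i$ flipped. The operator $L$ is symmetric for the counting measure.

**Definition 2 (Jump Fisher Information).** For $t>0$,
$$J(t)=\lim_{s\downarrow0}\frac{H(Y_{t+s}|M)-H(Y_t|M)}{ns}.$$

This is the definition of [1], with bit flips in place of stable noise.

### A. An Expression of $J(t)$

Write $Y_{t,\setminus i}$ for $Y_t$ without its $i$th coordinate, and set
$$r_i(t)=\mathbb E[Y_{t,i}\mid M,Y_{t,\setminus i}],\qquad j(r)=r\operatorname{artanh}r=\sum_{k\ge1}\frac{r^{2k}}{2k-1}.$$
The function $j$ is even and convex, and it maps $[0,1)$ increasingly onto $[0,\infty)$.

For a function $G(m,y)$, let $a_i=G|_{y_i=1}-G|_{y_i=-1}$. Then $L_iG=-a_iy_i/2$ and $e^{-G}L_ie^G=(e^{-a_iy_i}-1)/2$. Averaging over $y_i$ under $p_t$ gives
$$\begin{aligned}\mathbb E[L_iG\mid M,Y_{t,\setminus i}]&=-\tfrac12a_ir_i(t),\\ \mathbb E[e^{-G}L_ie^G\mid M,Y_{t,\setminus i}]&=\tfrac12\big(\cosh a_i-r_i(t)\sinh a_i-1\big).\end{aligned}\tag{2}$$

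### B. The de Bruijn Identity

**Theorem 1 (de Bruijn Identity for Bit Flips).** For $t>0$,
$$J(t)=\frac1n\sum_{i=1}^n\mathbb E\,j(r_i(t)),\qquad H(M|Y_t)=n\int_0^tJ(u)\,du.\tag{3}$$

*Proof.* Since $Y_t$ is uniform,
$$H(M)+H(Y_t|M)=H(M,Y_t)=n\ln2+H(M|Y_t).$$
Hence
$$nJ(t)=\frac d{dt}H(M|Y_t)=-\sum_{m,y}(Lp_t)\ln p_t=-\mathbb E[(L\ln p_t)(M,Y_t)].$$
For $G=\ln p_t$ we have $a_i=2\operatorname{artanh}r_i(t)$, so (2) gives the first formula. The second follows because $H(M|Y_t)$ is continuous at $t=0$ and $H(M|X)=0$. ∎

## IV. Information Inequalities Along the Flow

### A. A Fisher Information Inequality

Define $\bar r(t)\in[0,1)$ by $j(\bar r(t))=J(t)$.

**Theorem 2 (Fisher Information Inequality).** The function $e^t\bar r(t)$ is continuous, non-increasing and at most $1$ on $(0,\infty)$.

The bound cannot be improved, since $e^t\bar r(t)=1$ when $M=X$.

*Proof.* Continuity follows from (3). For $t\ge0$ and $s>0$, the vector $Y_{t+s}$ is $Y_t$ multiplied coordinatewise by independent signs of mean $e^{-s}$. Therefore
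$$r_i(t+s)=e^{-s}\,\mathbb E[r_i(t)\mid M,Y_{t+s,\setminus i}].\tag{4}$$
Taking $t=0$ shows that $|r_i(s)|\le e^{-s}$, so $e^s\bar r(s)\le1$. For $t>0$, equation (4) and the convexity of $j$ give
$$J(t+s)\le\frac1n\sum_i\mathbb E\,j\big(e^{-s}|r_i(t)|\big).$$

The power series of $j'$ has non-negative coefficients, so $u\mapsto\ln j'(e^u)$ is convex. Consequently $j'(e^{-s}r)/j'(r)$ is non-increasing in $r\in(0,1)$. This says that the map $j(r)\mapsto j(e^{-s}r)$ is concave. Jensen's inequality now yields $J(t+s)\le j(e^{-s}\bar r(t))$. ∎

### B. An Upper Bound on the Divergence

Let $Q_\rho$ be the law of $(M,Y)$ at correlation $\rho$, so that $p_t=Q_{e^{-t}}$. Let $H_\rho$ denote entropy under $Q_\rho$. Since $0\le H_\rho(M|Y)\le H_\rho(X|Y)=nW_\rho(1)$, there is a unique $\gamma\in[0,1]$ with $H_\rho(M|Y)=nW_\rho(\gamma)$.

**Theorem 3 (Divergence versus Equivocation).** Let $\rho_0,\rho_1\in[0,1)$. For every $n$ and every encoder,
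$$H_{\rho_0}(M|Y)=nW_{\rho_0}(\gamma)\quad\Longrightarrow\quad D(Q_{\rho_0}\|Q_{\rho_1})\le n\,\mathcal E(\gamma).\tag{5}$$

The idea is to run two copies of the flow from the same start. One moves at unit speed. The other changes its speed so as to reach correlation $\rho_0$ when the first reaches $\rho_1$. The growth of their divergence is controlled by the function
$$\ell(r,c)=\frac12\sup_{a\in\mathbb R}\{1-\cosh a+r(\sinh a-ca)\},\qquad |r|<1,\ c\in\mathbb R,\tag{6}$$
which is even in $r$. Define $\Phi_c$ on $[0,\infty)$ by $\Phi_c(j(r))=\ell(r,c)$.

We need two one-dimensional lemmas, which are proved in Appendix B.

**Lemma 2 (Shape of the Cost).** For every $c\in\mathbb R$, the function $\Phi_c$ is concave and non-decreasing. For $c>0$ and $0<r<1$, write $\Phi_c'(j(r))=c\,\omega(r,c)$. Then $\omega$ is non-increasing in $r$, non-increasing in $c\in(0,1]$, and non-decreasing in $c\in[1,\infty)$.

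For $\rho_0,\rho_1\in(0,1)$, put $t_k=-\ln\rho_k$, and for $0\le s\le t_1$ set
$$\varrho(s)=\frac{\sinh(t_1-s)+\rho_0\sinh s}{\sinh t_1},\qquad \tau(s)=-\ln\varrho(s),\qquad c(s)=\tau'(s).\tag{7}$$
Thus $\varrho>0$, $\varrho''=\varrho$, $\varrho(0)=1$ and $\varrho(t_1)=\rho_0$.

**Lemma 3 (Total Cost).** For $\gamma\in(0,1]$,
$$\int_0^{t_1}\ell\big(\gamma\varrho(s),c(s)\big)\,ds=\mathcal E(\gamma).$$

*Proof of Theorem 3.* For a fixed encoder, the divergence and $\gamma$ are continuous in $(\rho_0,\rho_1)\in[0,1)^2$. By Property 1(ii) we may therefore assume $\rho_0,\rho_1>0$.

If $\gamma=0$, then $M$ is a function of $Y$. Every pair $(x,y)$ has positive probability, so $M$ is constant and the divergence is zero. Assume from now on that $\gamma>0$.

*Step 1: a single crossing.* Let $J^*(t)=j(\gamma e^{-t})$. A change of variable gives $\int_0^{t_0}J^*=W_{\rho_0}(\gamma)$, so by Theorem 1,
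$$\int_0^{t_0}(J-J^*)\,dt=0.\tag{8}$$
Hence $e^{t^*}\bar r(t^*)=\gamma$ for some $t^*\in(0,t_0)$. By Theorem 2,
$$J\ge J^*\ \text{ on }(0,t^*],\qquad J\le J^*\ \text{ on }[t^*,\infty).\tag{9}$$

*Step 2: the shape of the path.* Let $s_0\le t_1$ be the first time at which $\varrho=\rho_0$. Since $\varrho$ is convex, $\varrho'<0$ on $[0,s_0)$ and $\varrho\le\rho_0$ on $[s_0,t_1]$. So $\tau$ maps $[0,s_0]$ increasingly onto $[0,t_0]$, with $c>0$ on $[0,s_0)$, and $\tau\ge t_0$ afterwards.

From $\varrho''=\varrho$ we get $(c-1)'=(c+1)(c-1)$. On $[0,s_0)$, therefore, $c-1$ keeps its sign and $|c-1|$ is non-decreasing. Since $\varrho$ decreases there, Lemma 2 shows that
$$\omega(s):=\omega\big(\gamma\varrho(s),c(s)\big)\ \text{ is non-decreasing on }(0,s_0).\tag{10}$$

*Step 3: the growth of the divergence.* Let $\mathcal D(s)=D(p_{\tau(s)}\|p_s)$. This function is smooth on $(0,t_1]$, and $\mathcal D(t_1)=D(Q_{\rho_0}\|Q_{\rho_1})$. By data processing,
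$$\mathcal D(s)\le n\,d\Big(\frac{1-\varrho(s)}2\,\Big\|\,\frac{1-e^{-s}}2\Big).$$
As $s\downarrow0$, both arguments tend to zero and their ratio tends to $c(0)\in(0,\infty)$. Hence $\mathcal D(0+)=0$.

Put $G=\ln(p_{\tau(s)}/p_s)$. By the symmetry of $L$,
$$\mathcal D'(s)=c(s)\sum_{m,y}(Lp_{\tau(s)})\,G-\sum_{m,y}e^G\,Lp_s=\mathbb E_{p_{\tau(s)}}\big[c(s)LG-e^{-G}Le^G\big].$$
We now use (2), the definition (6), the concavity of $\Phi_c$ and Theorem 1:
$$\frac{\mathcal D'(s)}n\le\frac1n\sum_i\mathbb E\,\ell\big(r_i(\tau(s)),c(s)\big)\le\Phi_{c(s)}\big(J(\tau(s))\big).\tag{11}$$

*Step 4: comparison.* Note that $\Phi_{c(s)}(J^*(\tau(s)))=\ell(\gamma\varrho(s),c(s))$. For $s\ge s_0$ we have $\tau(s)>t^*$. Then (9) and the monotonicity of $\Phi_c$ bound the right side of (11) by $\ell(\gamma\varrho(s),c(s))$.

For $0<s<s_0$, let $s^*\in(0,s_0)$ satisfy $\tau(s^*)=t^*$. Concavity, followed by (9) and (10), gives
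$$\begin{aligned}\Phi_{c(s)}\big(J(\tau(s))\big)&\le\ell(\gamma\varrho(s),c(s))+\omega(s)\,c(s)\,(J-J^*)(\tau(s))\\&\le\ell(\gamma\varrho(s),c(s))+\omega(s^*)\,c(s)\,(J-J^*)(\tau(s)).\end{aligned}$$
Since $c=\tau'$, the last term integrates to zero over $(0,s_0)$ by (8). Integrating (11) over $(0,t_1)$ and applying Lemma 3 proves (5). ∎

### C. A Second Bound When the Alternative Is Noisier

**Lemma 4.** If $0\le\rho_1<\rho_0<1$, then $D(Q_{\rho_0}\|Q_{\rho_1})\le H(M)-H_{\rho_0}(M|Y)$.

*Proof.* The right side equals $I(M;Y_{t_0})$, and there is equality when $\rho_1=0$.

Otherwise, let $g_t$ be the density of $p_t$ with respect to the product of its marginals. Let $\langle\cdot,\cdot\rangle$ be the inner product for that product measure. Put $u=(t_0+t_1)/2$ and $T=e^{(u-t_0)L}$. Then $T$ is a symmetric Markov operator with $g_u=Tg_{t_0}$ and $g_{t_1}=Tg_u$. By Jensen's inequality,
$$\begin{aligned}I(M;Y_{t_0})-D(p_{t_0}\|p_{t_1})&=\langle g_{t_0},\ln Tg_u\rangle\\&\ge\langle g_{t_0},T\ln g_u\rangle=\langle g_u,\ln g_u\rangle\ge0.\qquad∎\end{aligned}$$

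## V. Hypothesis Testing Under a Rate Constraint: The Optimal Exponent

Let $\beta_n(R,\epsilon)$ be the smallest type II error probability over all encoders of rate $R$ and all tests based on $(M,Y)$ whose type I error is at most $\epsilon$. The Stein exponent is
$$\Theta(R)=\lim_{\epsilon\to0}\liminf_{n\to\infty}-\frac1n\ln\beta_n(R,\epsilon).$$

**Theorem 4 (Optimal Error Exponent).** Let $R>0$ and let $\rho_0,\rho_1\in[0,1)$ be distinct. Then
$$\Theta(R)=\mathcal E(\gamma^*),$$
where $\gamma^*$ is the largest $\gamma\in[0,1]$ such that
$$\begin{cases}W_{\rho_0}(\gamma)+\mathcal E(\gamma)\le R&\text{if }\rho_1<\rho_0,\\ W_{\rho_0}(\gamma)\le R&\text{if }\rho_1>\rho_0.\end{cases}\tag{12}$$

For $\rho_1=0$ we have $\mathcal E(\gamma)=\phi(\gamma\rho_0)$, and (12) reads $\phi(\gamma)\le R$. This is the result of [3]. Changing the sign of $Y$ extends the theorem to pairs of non-positive correlations.

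*Proof.* **Converse.** Fix an encoder and define $\gamma$ as in (5). Write $D=D(Q_{\rho_0}\|Q_{\rho_1})$. We claim that $D\le n\mathcal E(\gamma^*)$.

If $\gamma\le\gamma^*$, this follows from Theorem 3. It covers the case $\rho_1>\rho_0$, because $nW_{\rho_0}(\gamma)\le H(M)\le nR$.

If $\rho_1<\rho_0$ and $\gamma>\gamma^*$, then $\gamma^*<1$, so (12) is an equality at $\gamma^*$. Lemma 4 then gives
$$D/n\le R-W_{\rho_0}(\gamma)\le R-W_{\rho_0}(\gamma^*)=\mathcal E(\gamma^*).$$

By data processing, any test with errors at most $\epsilon$ and $\beta$ satisfies $D\ge(1-\epsilon)\ln(1/\beta)-\ln2$. Hence $\Theta(R)\le\mathcal E(\gamma^*)$.

**Achievability.** Take $0<\gamma<\gamma^*$ and use the code of Section II-B with $\rho=\rho_0$. Choose $\eta$ small enough that $\Delta>0$. Accept the null hypothesis if the list consists of exactly one codeword $u$ and $\langle u,Y\rangle\le n(\gamma\rho_0+\eta)$. The type I error tends to zero by Lemma 1 and the law of large numbers.

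Let $\theta$ be the maximizer in (1). Condition on the code and on an $X$ for which the encoder succeeds. Under the alternative, $\mathbb E\,e^{\theta\langle U,Y\rangle}=e^{nK_{\gamma_n}(\theta)}$.

- If $\rho_1<\rho_0$, then $\theta>0$. Acceptance implies $\mathcal A$ or $\langle U,Y\rangle\ge n(\gamma\rho_0-\eta)$. By Chernoff's bound, the type II exponent is at least $\min\{\Delta,\mathcal E(\gamma)-|\theta|\eta\}$.
- If $\rho_1>\rho_0$, then $\theta<0$. Acceptance implies that the encoder fails or that $\langle U,Y\rangle\le n(\gamma\rho_0+\eta)$. The exponent is at least $\mathcal E(\gamma)-|\theta|\eta$.

By Markov's inequality, some fixed code has both errors within three times their averages. Let $\eta\to0$, noting that in the first case $R-W_{\rho_0}(\gamma)\ge\mathcal E(\gamma)$. Then let $\gamma\uparrow\gamma^*$. ∎

Property 1 now gives both ends of the curve.

**Corollary 1 (Critical Rate and Initial Slope).**

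- If $\rho_1<\rho_0$, then $\Theta(R)=d(q_0\|q_1)$ if and only if $R\ge h(q_0)+d(q_0\|q_1)$. Moreover
$$\lim_{R\to0}\frac{\Theta(R)}R=\Big(\frac{\rho_0-\rho_1}{1-\rho_0\rho_1}\Big)^2.$$
- If $\rho_1>\rho_0$, then $\Theta(R)=d(q_0\|q_1)$ if and only if $R\ge h(q_0)$. Moreover
$$\lim_{R\to0}\frac{\Theta(R)}R=\frac{(\rho_0-\rho_1)^2}{(1-\rho_0^2)(1-\rho_1^2)}.$$

## VI. Parameter Estimation Under a Rate Constraint: A Sharp Cramér–Rao Bound

For an encoder $f$, let
$$I_f(\rho)=\sum_{m,y}\frac{(\partial_\rho Q_\rho(m,y))^2}{Q_\rho(m,y)}$$
be the Fisher information about $\rho$ in $(M,Y)$. Let $\Gamma(R,\rho)$ be the largest $\gamma\in[0,1]$ with $W_{|\rho|}(\gamma)\le R$. It is continuous in $\rho$ and positive for $R>0$.

Define the local minimax risk
$$V_n(R,\rho,\delta)=\inf_{f,\hat\rho}\ \sup_{|\rho'-\rho|\le\delta}\mathbb E_{\rho'}\big(\hat\rho(M,Y)-\rho'\big)^2,$$
where $f$ ranges over encoders of rate $R$.

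**Theorem 5 (Optimal Fisher Information and Risk).** Let $R>0$ and $\rho\in(-1,1)$. For every $n$, every encoder of rate $R$ satisfies
$$I_f(\rho)\le n\,\frac{\Gamma(R,\rho)^2}{1-\rho^2}.\tag{13}$$
The ratio of $\max_fI_f(\rho)$ to the right side tends to $1$ as $n\to\infty$. Furthermore,
$$\lim_{\delta\to0}\liminf_{n\to\infty}nV_n(R,\rho,\delta)=\lim_{\delta\to0}\limsup_{n\to\infty}nV_n(R,\rho,\delta)=\frac{1-\rho^2}{\Gamma(R,\rho)^2}.\tag{14}$$

In particular, compression costs nothing exactly when $R\ge h(q)$.

*Proof.* By symmetry, assume $\rho\ge0$.

**Converse.** Apply Theorem 3 with $\rho_0=\rho$, so that $\gamma\le\Gamma(R,\rho)$. Keep the encoder fixed and let $\rho_1\downarrow\rho$. The left side of the inequality in (5) is $\frac12I_f(\rho)(\rho_1-\rho)^2+o((\rho_1-\rho)^2)$. Property 1(iv) then gives
$$I_f(\rho)\le\frac{n\gamma^2}{1-\rho^2},\qquad\text{where }H_\rho(M|Y)=nW_\rho(\gamma).\tag{15}$$
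This proves (13).

Let $\pi$ be a smooth prior density on $[\rho-\delta,\rho+\delta]$ that vanishes at the endpoints and has finite Fisher information $I(\pi)$. The van Trees inequality [24] states that the Bayes mean square error is at least $(\int I_f\,\pi+I(\pi))^{-1}$. Together with (13) and the continuity of $\Gamma$, this gives the lower bound in (14).

**Achievability.** Take $0<\gamma<\Gamma(R,\rho)$ and use the code of Section II-B. Choose $\eta$ so that $\Delta>0$, and take $\delta\le\eta/2$ with $\rho+\delta<1$. Set $\hat\rho=\langle u,Y\rangle/(n\gamma_n)$ if the list consists of one codeword $u$, and $\hat\rho=0$ otherwise.

Let $\mathcal B$ be the event that $\mathcal A$ occurs or that the selected codeword is missing from the list. By Lemma 1 and Hoeffding's inequality, its probability averaged over codes is exponentially small, uniformly for $|\rho'-\rho|\le\delta$.

Summing over a grid of mesh $1/n$, we find one code for which $\mathbb P_{\rho'}(\mathcal B)$ is exponentially small at all grid points. The likelihood ratio of $(X,Y)$ between any $\rho'$ and its nearest grid point is bounded by a constant. So the same estimate holds on the whole interval.

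Given any $X$ for which the encoder succeeds, the statistic $T=\langle U,Y\rangle/(n\gamma_n)$ has mean $\rho'$ and variance $(1-\rho'^2)/(n\gamma_n^2)$. Put $T=0$ when the encoder fails. Outside $\mathcal B$ we have $\hat\rho=T$, and both are bounded. Hence, uniformly in $\rho'$,
$$\mathbb E_{\rho'}(\hat\rho-\rho')^2\le\frac{1-\rho'^2}{n\gamma_n^2}+o(1/n).$$
Letting $n\to\infty$, then $\delta\to0$, then $\gamma\uparrow\Gamma(R,\rho)$ proves (14).

Finally, the score of $(X,Y)$ is $O(n)$, so $\partial_\rho\mathbb E_\rho\hat\rho=1+O(n\,\mathbb P_\rho(\mathcal B))\to1$. The ordinary Cramér–Rao inequality gives $I_f(\rho)\ge(1-o(1))\,n\gamma^2/(1-\rho^2)$. Thus (13) is asymptotically attained. ∎

Combining (15) with Property 1(i) gives a bound that does not involve the sample size.

**Corollary 2 (Cramér–Rao Bound per Bit).** If $M$ has at most $2^k$ values, then for every $n$,
$$I_f(\rho)\le\frac{2k\ln2}{(1-\rho^2)^2}.$$

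Theorem 5 with $R\to0$ shows that the constant is best possible. For one-way communication, this identifies the exact dependence on $\rho$ in the local problem of [17].

## VII. Conclusion

We determined the Stein exponent and the optimal estimation accuracy for the correlation of a doubly symmetric binary source when one sequence is compressed. In both problems, quantizing with a binary symmetric test channel and then binning is optimal at every rate.

Both converses come from one inequality between divergence and equivocation. The de Bruijn identity turns the equivocation into an integral of jump Fisher information. The Fisher information inequality restricts the shape of the integrand, and the same integrand controls how fast the two hypotheses separate.

The testing theorem requires that the two correlations do not have opposite signs. We have not settled the case of opposite signs, other sources such as the Gaussian, interactive protocols, or compression of both sequences.

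## Appendix A. Properties of the Rate and Exponent Functions

(i) This follows from the series
$$W_\rho(\gamma)=\sum_{k\ge1}\frac{(1-\rho^{2k})\gamma^{2k}}{2k(2k-1)}.$$

(ii) The function $K_\gamma$ is an average of log-moment generating functions of non-degenerate signs. It is therefore smooth and strictly convex, with
$$K_\gamma(0)=0,\qquad K_\gamma'(0)=\gamma\rho_1,\qquad K_\gamma''(0)=1-\rho_1^2.$$
Also $K_\gamma(\theta)\ge|\theta|+\ln\frac{1-\rho_1}2$. Since $\gamma\rho_0<1$, the maximizer exists, is unique, and stays in a bounded set locally in the parameters. The claims follow.

(iii) Let $G(\theta)=\theta\rho_0-K_1(\theta)$. Then
$$\mathcal E(\gamma)=\sup_\theta\Big\{\frac{1+\gamma}2G(\theta)+\frac{1-\gamma}2G(-\theta)\Big\},$$
so $\mathcal E$ is convex in $\gamma$. By (ii), $\mathcal E(0)=0$ and $\mathcal E(\gamma)>0$ for $\gamma>0$. Hence $\mathcal E$ is strictly increasing. At $\gamma=1$ it is the Cramér transform of a single sign, which equals $d(q_0\|q_1)$.

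(iv) In either limit the maximizer tends to zero, and a second-order Taylor expansion of $K_\gamma$ gives the result.

## Appendix B. The One-Bit Cost

### A. Proof of Lemma 2

Write $r=\tanh b$ and $S=\sinh b$ with $b\ge0$. Substituting $w=b-a$ in (6) gives
$$2\ell(r,c)=\sup_w\Big\{1-\frac{\cosh w}{\cosh b}+c(w-b)\tanh b\Big\}.\tag{16}$$
The supremum is attained at $\sinh w=cS$. In particular, $\ell$ is continuous.

Let $c>0$, and define
$$F_c(S)=\operatorname{arsinh}(cS)+\frac Sc\sqrt{1+c^2S^2},$$
so that $F_1(S)=b+\sinh b\cosh b$. Differentiating (16) at the maximizer, and using $j(r)=b\tanh b$, we get
$$2\cosh^2b\;\partial_b\ell=c\,\big(F_c(S)-F_1(S)\big),\qquad\cosh^2b\;\partial_bj=F_1(S).$$
Hence $2\omega(r,c)=F_c(S)/F_1(S)-1$.

Next, $F_c(0)=0$ and
$$F_c'(S)=\sqrt{1+S^2}\,\Big(\xi+\frac1\xi\Big),\qquad \xi^2=\frac{c^2(1+S^2)}{1+c^2S^2}=1+\frac{c^2-1}{1+c^2S^2}.$$
So $F_c(S)/F_1(S)$ is the average of $\frac12(\xi+1/\xi)$ over $[0,S]$, with a weight that does not depend on $c$.

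The quantity $\frac12(\xi+1/\xi)$ is at least $1$. It is non-increasing in $S$, because $\xi$ moves monotonically toward $1$ as $S$ grows. Thus $\omega\ge0$ and $\omega$ is non-increasing in $r$. This shows that $\Phi_c$ is non-decreasing and concave.

For fixed $S$, the quantity $\xi$ increases with $c$ and equals $1$ at $c=1$. This gives the stated monotonicity of $\omega$ in $c$.

For $c<0$, replacing $w$ by $-w$ in (16) gives $\Phi_c(v)=\Phi_{|c|}(v)+|c|v$, which is again concave and non-decreasing. The case $c=0$ follows by continuity. ∎

### B. Proof of Lemma 3

Let $\theta$ be the maximizer in (1). Put $\beta=\rho_1\tanh\theta$ and $\beta_s=\beta e^s$, so that $|\beta_s|<1$ on $[0,t_1]$. Define
$$x_\sigma(s)=\frac{\sigma e^{-s}+\beta e^s}{1+\sigma\beta}\quad(\sigma=\pm1),\qquad x=\frac{1+\gamma}2x_1+\frac{1-\gamma}2x_{-1}.$$
Then $x''=x$, $x(0)=\gamma$ and $x(t_1)=K_\gamma'(\theta)=\gamma\rho_0$. By (7), $x=\gamma\varrho$, and so $c\,x=-x'$.

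Let $a(s)=2\operatorname{artanh}\beta_s$. Then
$$a'=\sinh a=\frac{2\beta_s}{1-\beta_s^2},\qquad\cosh a=\frac{1+\beta_s^2}{1-\beta_s^2}.$$
Each $x_\sigma$ satisfies $(x_\sigma+x_\sigma')+\beta_s^2(x_\sigma-x_\sigma')=2\beta_s$. Therefore
$$x'=\sinh a-x\cosh a.$$
This is the first-order condition for the concave maximization (6) at $(x(s),c(s))$. Consequently
$$2\ell(x,c)=1-\cosh a+x\sinh a+ax'=\frac d{ds}\big[a\,x+\ln(1-\beta_s^2)\big].$$
Since $\beta_{t_1}=\tanh\theta$, integration gives
$$\begin{aligned}\int_0^{t_1}\ell(x,c)\,ds&=\theta\gamma\rho_0-\ln\cosh\theta-\frac{1+\gamma}2\ln(1+\beta)-\frac{1-\gamma}2\ln(1-\beta)\\&=\theta\gamma\rho_0-K_\gamma(\theta)=\mathcal E(\gamma).\qquad∎\end{aligned}$$
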